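\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newenvironment{proofclaim}{\noindent\textit{Proof of claim.}}{\hfill$\triangle$\medskip}

\title{Persistence of Gaussian Processes with a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
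Let $\PP(T)$ be the probability that a stationary Gaussian process with a spectral gap stays positive on $[0,T]$. For a regular compactly supported spectral measure we prove that $T^{-2}\log\PP(T)$ has a limit, and express the limit through logarithmic energies determined by the support. We evaluate it for a single gap in discrete time, and find explicit asymptotics for unbounded spectra with stretched exponential or power tails.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a real centered stationary Gaussian process with time in $\Z$ or in $\R$. In the second case its paths are assumed to be continuous. The law of $X$ is determined by its spectral measure $\rho$, a finite symmetric measure on the unit circle $\T$ or on the line:
$$\E X(t)X(0)=\int_\T z^t\,d\rho(z)\qquad\text{or}\qquad \E X(t)X(0)=\int_\R e^{i\lambda t}\,d\rho(\lambda).$$
The persistence probability of $X$ is
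$$\PP(T)=\Prob\big(X(t)>0\ \text{ for all }\ 0\le t\le T\big).$$

The study of $\PP(T)$ goes back to the one-sided barrier problem for Gaussian noise \cite{Sl}. In statistical physics it is the probability that a fluctuating quantity has not yet changed its sign, see \cite{BMS}. Its decay is governed by the behavior of $\rho$ near the zero frequency \cite{FFN}. When $\rho$ has a positive finite density there, the decay is typically exponential, and the existence of the exponent was proved in \cite{FFM}.

We consider the opposite situation. The process has a \emph{spectral gap} if the zero frequency (the point $1\in\T$ or $0\in\R$) lies outside $\Sigma=\supp\rho$. A function with a spectral gap has to oscillate, so persistence becomes much less likely. Krishna and Krishnapur \cite{KK} proved that in discrete time $\PP(T)\ge e^{-CT^2}$ whenever $\rho$ has an absolutely continuous part. Feldheim, Feldheim and Nitzan \cite{FFN} obtained upper bounds of the same order for processes with a gap, and a doubly exponential upper bound in continuous time when $\rho$ also has heavy tails. Feldheim, Feldheim, Jaye, Nazarov and Nitzan \cite{FFJNN} showed that a gap $(-\delta,\delta)$ always forces $\PP(T)\le e^{-c\delta^2T^2}$, with an absolute constant $c$.

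These results identify the quadratic order, but their constants do not match. They leave open whether $T^{-2}\log\PP(T)$ converges and, if it does, which feature of $\rho$ the limit measures. To our knowledge the finite limit has not been found for any process with a gap.

We answer both questions for regular spectral measures. This class, defined in section \ref{poly}, contains every measure on finitely many arcs or bounded intervals whose density is positive almost everywhere on them. Our main result, theorem \ref{main} in section \ref{proof}, says that in discrete and in continuous time
$$\log\PP(T)=-\big(\kappa_\Sigma+o(1)\big)T^2,$$
where $\kappa_\Sigma$ depends only on the support. In discrete time $\kappa_\Sigma$ is half the difference of two logarithmic energies. In continuous time it is a limit of such differences, for which we have no closed form. For a sequence whose spectrum fills the circle except for the gap $|\arg z|<\delta$,
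\begin{equation}\label{arc}
\kappa_\Sigma=\frac{\pi-\delta}4\,\tan\frac\delta2-\frac12\log\cos\frac\delta2 .
\end{equation}

For unbounded spectra the decay is faster, and theorem \ref{tails} gives it explicitly. If the density outside $(-\delta,\delta)$ behaves like $e^{-A|\lambda|^\gamma}$, then $-\log\PP(T)$ is asymptotic to an explicit multiple of $T^{2+1/\gamma}$. If it behaves like $|\lambda|^{-\alpha}$, then $\log\log(1/\PP(T))\sim\delta T/\alpha$. Irregular spectral measures are not treated in this paper.

Our formula for $\kappa_\Sigma$ has a parallel in Poltoratski's solution of the Gap Problem \cite{P}. There the possible size of a spectral gap is found by placing charges on the support and comparing their Coulomb energy with that of evenly spread charges, the excess being measured against the square of the length. A similar comparison appears here for a probability. Up to a factor $e^{o(T^2)}$, the square of $\PP(T)$ is the ratio of the partition functions of two Coulomb gases. One gas is rotation invariant and the other is attracted to $\Sigma$, and $\kappa_\Sigma$ is half the excess of energy. The Toeplitz kernels and multipliers of \cite{P} are not needed here.

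Two probabilistic devices come from earlier work on persistence. One tests a positive path against a positive kernel with small Fourier transform \cite{FFN,FFJNN}. The other shifts the process and confines it to a small ball, as in \cite{FFN}. We show that the optimal forms of these devices are dual to each other, so that the two bounds meet. The optimal kernels are identified with the help of a theorem of Bergweiler and Eremenko \cite{BE}.

\medskip

The sections contain the following.

\begin{itemize}
\item Section \ref{det} reduces the probability that a Gaussian vector is positive to a ratio of determinants.
\item Section \ref{poly} solves asymptotically the extremal problem for polynomials that enters this ratio.
\item Section \ref{def} defines $\kappa_\Sigma$ and derives \eqref{arc}.
\item Section \ref{proof} states and proves the main theorem.
\item Section \ref{unb} deals with unbounded spectra.
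\item Section \ref{tech} collects the Gaussian inequalities and the lemmas used along the way.
\item Section \ref{app} is an appendix, in which the theorem from \cite{BE} is put in the form we need.
\end{itemize}

\section{Persistence as a ratio of two determinants}\label{det}

Let $\xi=(\xi_1,\dots,\xi_n)$ be a centered Gaussian vector with invertible covariance matrix $\Gamma$. For $a\in(0,\infty)^n$ and $D=\operatorname{diag}(a_j)$ put
$$\Phi_\Gamma(a)=\left(\frac{\det D^2}{\det(D^2+\Gamma)}\right)^{1/2}.$$
By lemma \ref{box}, this is the probability of the box $\{|\xi_j|\le a_j\ \forall j\}$ up to a factor $3^{\pm n}$. The box that matters for us has the sides
\begin{equation}\label{mj}
m_j=\min\big\{\langle\Gamma p,p\rangle^{1/2}:\ p\in[0,\infty)^n,\ p_j=1\big\}.
\end{equation}

\begin{prop}\label{orthant}
With an absolute constant $C$,
$$\big|\log\Prob(\xi_j>0\ \forall j)-\log\Phi_\Gamma(m)\big|\le Cn\log 2n.$$
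If a centered Gaussian vector $\tilde\xi$ has covariance $\tilde\Gamma$ with $\Gamma\le\tilde\Gamma\le s^2\Gamma$, $s\ge1$, then
\begin{equation}\label{margin}
\log\Prob\Big(\tilde\xi_j\ge\frac{m_j}{2n}\ \forall j\Big)\ge\log\Phi_\Gamma(m)-n\log s-Cn\log 2n.
\end{equation}
\end{prop}

\begin{proof}
Write $|x|_\Gamma=\langle\Gamma^{-1}x,x\rangle^{1/2}$ and let $p^{(j)}$ be the minimizer in \eqref{mj}. If all coordinates of $\xi$ are positive, then
$$0<\xi_j\le\langle p^{(j)},\xi\rangle\le m_j|\xi|_\Gamma.$$
Positivity depends only on the direction of $\Gamma^{-1/2}\xi$, which is independent of $|\xi|_\Gamma$. Moreover, $|\xi|_\Gamma^2\le2n$ with probability at least $1/2$. Therefore
$$\Prob(\xi_j>0\ \forall j)\le2\,\Prob\big(|\xi_j|\le\sqrt{2n}\,m_j\ \forall j\big),$$
and lemma \ref{box} gives the upper estimate.

The lower estimate follows from \eqref{margin} with $s=1$. To prove \eqref{margin}, note that by minimality $(\Gamma p^{(j)})_k\ge0$ for $k\ne j$, with equality whenever $p^{(j)}_k>0$. It follows that $(\Gamma p^{(j)})_j=m_j^2$. Thus the vector $\Gamma p^{(j)}/m_j$ is non-negative, has $\Gamma$-norm $1$, and its $j$-th coordinate is $m_j$. The average $h$ of these $n$ vectors satisfies
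$$|h|_{\tilde\Gamma}\le|h|_\Gamma\le1,\qquad h_j\ge m_j/n\quad\text{for all }j.$$
By the shift inequality \eqref{CM}, the probability in \eqref{margin} is at least
$$\Prob\Big(|\tilde\xi_j-h_j|\le\frac{m_j}{2n}\ \forall j\Big)\ge e^{-1/2}\,\Prob\Big(|\tilde\xi_j|\le\frac{m_j}{2n}\ \forall j\Big).$$
Since $\Phi_{\tilde\Gamma}(a)\ge\Phi_\Gamma(a/s)$, another application of lemma \ref{box} finishes the proof.
\end{proof}

\section{Polynomials with non-negative coefficients: the extremal version of the persistence problem}\label{poly}

We write $\|\cdot\|_\Sigma$ for the supremum norm on $\Sigma$.

\begin{definition}
A measure $\rho$ with compact support $\Sigma$ in $\T$ or $\R$ is \emph{regular} if the following two conditions hold. First, $\Sigma$ has positive capacity, and its Green function $g$ with pole at infinity, extended by zero, is continuous on $\C$. Second,
\begin{equation}\label{BM}
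\|p\|_\Sigma\le e^{o(N)}\|p\|_{L^2(\rho)}
\end{equation}
uniformly over polynomials of degree at most $N$.
\end{definition}

When $g$ is continuous, \eqref{BM} is equivalent to regularity in the sense of Stahl and Totik. By the Erd\H os--Tur\'an criterion it holds if $\Sigma$ is a finite union of non-degenerate arcs or intervals and the absolutely continuous part of $\rho$ has positive density almost everywhere on $\Sigma$. See \cite[Chapters 3 and 4]{ST}.

In the rest of this section time is discrete and $\rho$ is a regular probability measure on $\T$. Let $\Gamma$ be the covariance matrix of $(X(0),\dots,X(N))$. It is invertible because $\Sigma$ is infinite. If a real vector $p$ is identified with the polynomial $\sum p_jz^j$, then $\langle\Gamma p,p\rangle=\|p\|^2_{L^2(\rho)}$.

Denote by $\mathcal P_N$ the set of polynomials of degree at most $N$ with non-negative coefficients and $\|p\|_\Sigma\le1$. Put
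$$M_{N,j}=\max\{p_j:\ p\in\mathcal P_N\},\qquad 0\le j\le N.$$
By \eqref{BM}, the numbers \eqref{mj} satisfy
\begin{equation}\label{mM}
M_{N,j}\le1/m_j\le e^{o(N)}M_{N,j}.
\end{equation}

Non-negative coefficients imply $|p(z)|\le p(|z|)$. This suggests the following definition.

\begin{definition}
A subharmonic function $v$ on $\C$ is \emph{admissible} if
$$v(z)\le\log^+|z|+O(1),\qquad v\le0\ \text{ on }\Sigma,\qquad v(z)\le v(|z|)\ \text{ on }\C.$$
We denote by $V$ the supremum of all admissible functions and put $U(z)=V(|z|)$.
\end{definition}

\begin{prop}\label{V}
The function $V$ is admissible, $V(\bar z)=V(z)$ and $\log^+|z|\le V\le g$. The function $U$ is continuous and subharmonic, and $V$ is harmonic on the open set $\{z\notin\Sigma:\ V(z)<U(z)\}$. There are a constant $c$ and probability measures $\mu_V,\mu_U$ that integrate $\log^+|z|$, such that
\begin{equation}\label{rep}
V(z)=c+\int\log|z-\zeta|\,d\mu_V(\zeta),\qquad U(z)=c+\int\log|z-\zeta|\,d\mu_U(\zeta).
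\end{equation}
\end{prop}

\begin{proof}
The function $\log^+|z|$ is admissible, every admissible function is at most $g$, and the class is invariant under conjugation. For admissible $v$ we have $v(r)=\max_{|z|=r}v$, which is a non-decreasing convex function of $\log r$. Hence the same is true of $V(r)$, and $V(r)$ is continuous for $r>0$. Since $g$ is also continuous, the upper regularization of $V$ is admissible and so coincides with $V$. The function $U(z)=\max_{|\zeta|=|z|}V(\zeta)$ is then continuous and subharmonic.

Let $z\notin\Sigma$ and $V(z)<U(z)$. On a small closed disk around $z$ we have $\max V<\min U$, so the disk misses $[0,\infty)$. We may assume that it misses $\Sigma$ as well. The Poisson modification of $V$ in this disk is admissible. Hence it equals $V$, and $V$ is harmonic there.

Both $V$ and $U$ are $\log^+|z|+O(1)$. By Jensen's formula their Riesz measures have mass $1$ and integrate $\log^+|z|$. This gives \eqref{rep}, a priori with two constants $c_V$ and $c_U$. Finally,
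$$c_V+\log r\le\max_{|z|=r}V\le c_V+\int\log(r+|\zeta|)\,d\mu_V(\zeta),$$
so that $U(r)-\log r\to c_V$ as $r\to\infty$. The same argument applied to $U$ gives the limit $c_U$. Thus $c_U=c_V$.
\end{proof}

For $0\le t\le1$ put
$$\psi(t)=\inf_{r>0}\big(U(r)-t\log r\big).$$
This is a concave function with $0\le\psi\le U(1)$.

\begin{prop}\label{profile}
We have $0\le\log M_{N,j}\le N\psi(j/N)$ and
$$\sum_{j=0}^N\big|\log m_j+N\psi(j/N)\big|=o(N^2).$$
\end{prop}

\begin{proof}
Monomials show that $M_{N,j}\ge1$. If $p\in\mathcal P_N$, then $N^{-1}\log|p|$ is admissible. Hence $p_jr^j\le p(r)\le e^{NU(r)}$ for all $r>0$, which is the upper bound. By \eqref{mM} and dominated convergence, it remains to show that for $0<t<1$
\begin{equation}\label{liminf}
\liminf_{N\to\infty}N^{-1}\log M_{N,\lfloor tN\rfloor}\ge\psi(t).
\end{equation}

We use supermultiplicativity, as in Zaharjuta's treatment of Chebyshev constants \cite{Z}. Products of polynomials give
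$$M_{N+N',j+j'}\ge M_{N,j}M_{N',j'}.$$
Let $\psi_1$ be the least concave function on $[0,1]$ with $\psi_1(j/n)\ge n^{-1}\log M_{n,j}$ for all $n\ge1$ and $0\le j\le n$.

Suppose that $t=\theta_1j_1/n_1+\theta_2j_2/n_2$ is a convex combination. Put $j=\lfloor tN\rfloor$ and $k_i=\lfloor\theta_i(N-1/t)/n_i\rfloor$. Then
$$\sum_i k_ij_i\le j,\qquad \sum_i k_i(n_i-j_i)\le N-j.$$
Completing the product by a monomial we get $M_{N,j}\ge M_{n_1,j_1}^{k_1}M_{n_2,j_2}^{k_2}$. Consequently the left-hand side of \eqref{liminf} is at least $\psi_1(t)$.

By concavity there is $r>0$ such that the maximum of $\psi_1(t')+t'\log r$ over $[0,1]$ is attained at $t'=t$. Denote this maximum by $y$. Every $p\in\mathcal P_n$ then satisfies $p(r)\le(n+1)e^{ny}$. Passing to powers of $p$ removes the factor $n+1$. By lemma \ref{approx}, $U(r)\le y$, and so $\psi(t)\le U(r)-t\log r\le\psi_1(t)$.
\end{proof}

\section{The main definition}\label{def}

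The logarithmic energy of a measure $\mu$ is
$$\EE(\mu)=\iint\log\frac1{|z-\zeta|}\,d\mu(z)\,d\mu(\zeta).$$
By proposition \ref{V} it is finite for $\mu_V$ and $\mu_U$.

\medskip
\noindent\textbf{Physical interpretation.}
Think of $\mu_V$ as a cloud of planar charges. Each charge either sits on $\Sigma$ or floats at a point where $V=U$. The cloud $\mu_U$ is spread evenly over every circle centered at the origin. By \eqref{rep}, it creates the same potential as $\mu_V$ along the positive half-axis. We shall compare the energies of the two clouds.

\medskip
\noindent\textbf{Key example.}
Let $\Sigma=\{e^{i\theta}:\ \delta\le|\theta|\le\pi\}$, $0<\delta<\pi$. Put $c_0=\cos(\delta/2)$ and $s_0=\sin(\delta/2)$. If $G$ denotes the Green function of the complement of $[-1,1]$, then
$$g(e^{2\zeta})=\operatorname{Re}\zeta+G\Big(\frac{\cosh\zeta}{c_0}\Big).$$
For $\operatorname{Re}\zeta=s$, the point $c_0^{-1}\cosh\zeta$ lies on the ellipse with semi-axes $c_0^{-1}\cosh s$ and $c_0^{-1}|\sinh s|$. The level curve of $G$ through $c_0^{-1}\cosh s$ is the ellipse with the same major axis and with minor semi-axis $c_0^{-1}(\sinh^2s+s_0^2)^{1/2}$, which is larger. Hence $g(z)\le g(|z|)$ and $V=g$. Thus $\mu_V$ is the equilibrium measure of the arc and
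$$\EE(\mu_V)=-\log c_0.$$

Next, $U(e^{2s})=s+\operatorname{arccosh}(c_0^{-1}\cosh s)$. Differentiating,
$$\mu_U\{|z|\le e^{2s}\}=\frac{1+\tau(s)}2,\qquad\tau(s)=\frac{\sinh s}{(\sinh^2s+s_0^2)^{1/2}}.$$
For a rotation invariant measure, $\log|z-\zeta|$ in the energy may be replaced by $\log\max(|z|,|\zeta|)$. Since $\tau$ is odd, we obtain
\begin{align*}
\EE(\mu_U)&=-\int_\R2s\,d\,\frac{(1+\tau)^2}4=-\int_0^\infty(1-\tau^2)\,ds\\
&=-\int_0^1\frac{s_0^2\,du}{s_0^2+c_0^2u^2}=-\frac{\pi-\delta}2\tan\frac\delta2 ,
\end{align*}
where $u=\tanh s$.

\medskip
\noindent\textbf{Main definition.}
Let $\Sigma$ be the support of a regular symmetric measure. If time is discrete, so that $\Sigma\subset\T$, put
\begin{equation}\label{kappa}
\kappa_\Sigma=\tfrac12\big(\EE(\mu_V)-\EE(\mu_U)\big).
\end{equation}
If time is continuous, so that $\Sigma\subset\R$, let $b=\max\Sigma$ and $\Sigma(\e)=\{e^{i\e\lambda}:\lambda\in\Sigma\}$, and put
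\begin{equation}\label{kappaR}
\kappa_\Sigma=\sup_{0<\e<\pi/b}\e^{-2}\kappa_{\Sigma(\e)}.
\end{equation}
The right-hand side is defined by lemma \ref{transfer}.

\begin{rem}
Formula \eqref{kappa} is the counterpart of the numerator in the energy condition of \cite{P}. There the reference configuration is evenly spaced on an interval. Here it is evenly spread in angle, and its radial distribution is dictated by the extremal function $V$.
\end{rem}

\begin{example}
For the arc of the key example, \eqref{kappa} becomes \eqref{arc}. As $\delta\to0$ we get $\kappa_\Sigma\sim\pi\delta/8$. So for a small gap the true exponent is linear in $\delta$, while the universal bound of \cite{FFJNN} is quadratic.
\end{example}

\section{The main theorem}\label{proof}

\begin{thm}\label{main}
Let $X$ be a stationary Gaussian process on $\Z$ or on $\R$ whose spectral measure is regular, with compact support $\Sigma$. Then
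$$\lim_{T\to\infty}\frac{\log\PP(T)}{T^2}=-\kappa_\Sigma.$$
The number $\kappa_\Sigma$ is finite, and it is positive if and only if $X$ has a spectral gap. The supremum in \eqref{kappaR} equals the limit as $\e\to0$.
\end{thm}

We normalize $\rho$ to be a probability measure. For a measure $\nu$ on $\C$, let $G_N(\nu)$ be the Gram determinant of $1,z,\dots,z^N$ in $L^2(\nu)$. By Heine's formula it is the partition function of a Coulomb gas:
\begin{equation}\label{heine}
G_N(\nu)=\frac1{(N+1)!}\int\prod_{0\le i<l\le N}|z_i-z_l|^2\,d\nu(z_0)\cdots d\nu(z_N).
\end{equation}
We denote by $S$ the normalized area measure on the Riemann sphere $\hat\C$, and write $\sinc x=(\sin x)/x$.

\begin{proof}
I) \emph{Discrete time.} Let $N=\lfloor T\rfloor$. Put
$$d\nu_N=e^{-2NU}dS,\qquad Q=0\ \text{ on }\Sigma,\qquad Q=U\ \text{ on }\C\setminus\Sigma.$$

\begin{claim}\label{c1}
Uniformly over polynomials of degree at most $N$,
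$$\sup_\C|p|e^{-NU}\le e^{o(N)}\|p\|_{L^2(\nu_N)},\qquad\sup_\C|p|e^{-NQ}\le e^{o(N)}\|p\|_{L^2(\rho+\nu_N)}.$$
\end{claim}

\begin{proofclaim}
For $|z|\le1$ the first inequality follows from the mean value inequality on a disk of radius $1/N$ and the continuity of $U$. For $|z|\ge1$ apply the same argument to $z^Np(1/z)$ and to $U(1/z)+\log|z|$, which is continuous at the origin. The second inequality follows from the first and \eqref{BM}.
\end{proofclaim}

Let $d_j=\|z^j\|_{L^2(\nu_N)}$. Since $\sup|z|^je^{-NU}=e^{-N\psi(j/N)}$, the claim gives
$$\log d_j=-N\psi(j/N)+o(N)$$
uniformly in $j$. By proposition \ref{profile} and lemma \ref{box},
$$\log\Phi_\Gamma(m)=\log\Phi_\Gamma(d)+o(N^2).$$
The monomials are orthogonal in $L^2(\nu_N)$, and $\Gamma$ is their Gram matrix in $L^2(\rho)$. Therefore proposition \ref{orthant} yields
\begin{equation}\label{ratio}
\log\PP(T)=\frac12\log\frac{G_N(\nu_N)}{G_N(\rho+\nu_N)}+o(N^2).
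\end{equation}

For $F=U,V,Q$ consider the kernel
$$k_F(z,\zeta)=F(z)+F(\zeta)-\log|z-\zeta|.$$
It is the logarithmic kernel of the chordal metric plus $f(z)+f(\zeta)$, where $f=F-\frac12\log(1+|z|^2)$ is bounded. For $F=U,Q$ the function $f$ is lower semicontinuous on $\hat\C$ and continuous at infinity. For these two functions put
$$W(F)=\min_\mu\iint k_F\,d\mu\,d\mu,$$
the minimum being taken over probability measures on $\hat\C$.

We use two classical facts, see \cite[Chapter 4]{BHS}. For a symmetric lower semicontinuous kernel $k$ on a compact metric space, the minimum of $\frac1{n(n-1)}\sum_{i\ne l}k(z_i,z_l)$ over $n$-point configurations tends to the minimal energy of a probability measure. Also, the difference of two distinct probability measures of finite energy on the sphere has strictly positive chordal logarithmic energy.

\begin{claim}\label{c2}
As $N\to\infty$,
$$N^{-2}\log G_N(\nu_N)\to-W(U),\qquad N^{-2}\log G_N(\rho+\nu_N)\to-W(Q).$$
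\end{claim}

\begin{proofclaim}
The argument is standard, compare \cite{BB}. We give it for the second limit; the first is identical. Let
$$Z_N=\sup\prod_{i<l}|z_i-z_l|^2\prod_ie^{-2NQ(z_i)}=\sup\exp\Big(-\sum_{i\ne l}k_Q(z_i,z_l)\Big),$$
where the supremum is over $z_0,\dots,z_N$. By the first fact above, $N^{-2}\log Z_N\to-W(Q)$. Since $\rho+\nu_N\le e^{-2NQ}(\rho+S)$, formula \eqref{heine} gives $G_N(\rho+\nu_N)\le2^{N+1}Z_N$. The Vandermonde determinant has degree $N$ in each variable. Applying claim \ref{c1} to the variables one after another, we get
$$Z_N\le e^{o(N^2)}(N+1)!\,G_N(\rho+\nu_N).$$
\end{proofclaim}

\begin{claim}\label{c3}
We have $W(Q)=2c-\EE(\mu_V)$ and $W(U)=2c-\EE(\mu_U)$. If $\mu_U\ne\mu_V$, then $W(U)>W(Q)$.
\end{claim}

\begin{proofclaim}
By \eqref{rep}, for every $z\in\C$
$$\int k_V(z,\zeta)\,d\mu_V(\zeta)=c+\int V\,d\mu_V=2c-\EE(\mu_V)=:W_0.$$
Therefore any probability measure $\mu$ of finite energy satisfies
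$$\iint k_V\,d\mu\,d\mu=W_0+\iint k_V\,d(\mu-\mu_V)\,d(\mu-\mu_V)\ge W_0,$$
with equality only for $\mu=\mu_V$. By proposition \ref{V}, $V\le Q$ everywhere and $V=Q$ on the support of $\mu_V$. Hence $W(Q)=W_0$. The same computation with $U$ in place of $V$ and $Q$ gives $W(U)=2c-\EE(\mu_U)$, attained at $\mu_U$. Finally, if $\mu_U\neq\mu_V$, then
$$W(U)\ge\iint k_V\,d\mu_U\,d\mu_U>W_0.$$
\end{proofclaim}

Together with \eqref{ratio}, the last two claims show that
$$N^{-2}\log\PP(T)\to\tfrac12\big(W(Q)-W(U)\big)=-\kappa_\Sigma.$$

For later use, note that the maximum principle gives
\begin{equation}\label{U1}
V(z)\le U(1)+\log^+|z|.
\end{equation}
If $1\in\Sigma$, then $U(1)=0$. Hence $V=U=\log^+|z|$ and $\kappa_\Sigma=0$. If $1\notin\Sigma$, the function $\log(|1+z|/\|1+z\|_\Sigma)$ is admissible and positive at $1$. Then $U>0=V$ on $\Sigma$, so $\mu_U\ne\mu_V$, and $\kappa_\Sigma>0$ by claim \ref{c3}.

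\medskip

II) \emph{Continuous time.} For $0<\e<\pi/b$ the sequence $X(\e k)$ has a regular spectral measure with support $\Sigma(\e)$, by lemma \ref{transfer}. A path that is positive on $[0,T]$ is positive on the grid. Hence part I gives
\begin{equation}\label{easy}
\liminf_{T\to\infty}\frac{-\log\PP(T)}{T^2}\ge\sup_{0<\e<\pi/b}\e^{-2}\kappa_{\Sigma(\e)}.
\end{equation}
For the opposite inequality we have to pass from a grid to the whole interval. Let $V_\e,U_\e$ be the extremal functions of $\Sigma(\e)$.

\begin{claim}\label{c4}
There is a constant $C_0$, depending only on $\Sigma$, such that $U_\e(1)\le C_0\e$.
\end{claim}

\begin{proofclaim}
We may assume that $0\notin\Sigma$. The function $v(\zeta)=\e^{-1}V_\e(e^{i\e\zeta})$ is subharmonic and vanishes on $\Sigma$. By \eqref{U1} it is at most $v(0)+2b$ for $|\zeta|\le2b$. Let $\theta>0$ be the harmonic measure of $\Sigma$ at the origin in the domain $\{|\zeta|<2b\}\setminus\Sigma$. Then $v(0)\le(1-\theta)(v(0)+2b)$, so that $v(0)\le2b/\theta$.
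\end{proofclaim}

Fix $0<\eta<1$. Let $\e$ be so small that $\e b<1$ and
\begin{equation}\label{eps}
\frac\eta\e\log\frac1{\e b}>2C_0+3.
\end{equation}
Put $n=\lfloor\eta T/\e\rfloor$ and let $\beta$ be the $n$-fold convolution of the uniform probability density on $[-\e/2,\e/2]$. It is supported in $[-\eta T/2,\eta T/2]$, and $\hat\beta(\lambda)=\sinc^n(\e\lambda/2)$. For $|\lambda|\le b$,
$$1\le1/\hat\beta(\lambda)\le s:=e^{\eta\e b^2T}.$$
Write $X$ in its spectral representation and define two more processes:
\begin{gather*}
X(t)=\int e^{i\lambda t}\,dZ(\lambda),\qquad\tilde X(t)=\int\frac{e^{i\lambda t}}{\hat\beta(\lambda)}\,dZ(\lambda),\\
Y(t)=\e\sum_k\tilde X(\e k)\beta(t-\e k).
\end{gather*}
The weights in the last sum are non-negative and add up to $1$. For $0\le t\le T$ they involve only $N+1$ consecutive grid points, where $N=\lceil(1+\eta)T/\e\rceil$.

The covariance matrix of $\tilde X$ at these points lies between $\Gamma$ and $s^2\Gamma$, where $\Gamma$ is that of $X$. By \eqref{mM}, proposition \ref{profile} and claim \ref{c4}, $m_j\ge e^{-2C_0T-o(T)}$ for all $j$. Thus \eqref{margin} and part I imply
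\begin{equation}\label{Y}
\log\Prob\Big(\min_{[0,T]}Y>e^{-(2C_0+1)T}\Big)\ge-\Big((1+\eta)^2\e^{-2}\kappa_{\Sigma(\e)}+2\eta b^2+o(1)\Big)T^2.
\end{equation}

By the Poisson summation formula,
$$Y(t)-X(t)=\sum_{l\ne0}e^{2\pi ilt/\e}\int r_l(\lambda)e^{i\lambda t}\,dZ(\lambda),\qquad r_l(\lambda)=\frac{\hat\beta(\lambda+2\pi l/\e)}{\hat\beta(\lambda)}.$$
On $\Sigma$ we have
$$|r_l(\lambda)|=\left|\frac{\lambda}{\lambda+2\pi l/\e}\right|^n\le\left(\frac{\e b}{\pi|l|}\right)^n.$$
Estimate the maximum of each integral on $[0,T]$ by its value at $0$ plus the $L^1$-norm of its derivative. By \eqref{eps}, for large $T$ this gives
$$\E\max_{[0,T]}|Y-X|\le CT(\e b)^n\le e^{-(2C_0+2)T}.$$
By \eqref{conc}, the maximum exceeds $e^{-(2C_0+1)T}$ with probability at most $\exp(-e^T)$. This is negligible compared with the probability in \eqref{Y}. We conclude that for all sufficiently small $\e$
$$\limsup_{T\to\infty}\frac{-\log\PP(T)}{T^2}\le(1+\eta)^2\e^{-2}\kappa_{\Sigma(\e)}+2\eta b^2.$$
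In particular, the left-hand side is finite. Take the lower limit as $\e\to0$, let $\eta\to0$, and compare with \eqref{easy}. This proves that the limit in the theorem exists and that
$$\lim_{T\to\infty}\frac{-\log\PP(T)}{T^2}=\lim_{\e\to0}\e^{-2}\kappa_{\Sigma(\e)}=\kappa_\Sigma.$$
Since $0\in\Sigma$ if and only if $1\in\Sigma(\e)$, the statement about positivity follows from part I.
\end{proof}

\section{Unbounded spectra}\label{unb}

When all frequencies outside the gap are present, the role of $N\psi$ is played by a semicircle, and the asymptotics become explicit.

\begin{thm}\label{tails}
Let $X$ be a stationary Gaussian process on $\R$ with spectral density $w$. Suppose that $w=0$ on $(-\delta,\delta)$, $\delta>0$, and that $\log w$ is bounded on compact subsets of $[\delta,\infty)$.

1) If $\log w(\lambda)\sim-A\lambda^\gamma$ as $\lambda\to\infty$, where $A,\gamma>0$, then
\begin{align*}
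-\log\PP(T)&\sim\frac1{4\pi}\int_0^T\!\!\int_\R\Big(2\delta\sqrt{t(T-t)}-A|\lambda|^\gamma\Big)_+d\lambda\,dt\\
&=\frac{\gamma}{4\pi(\gamma+1)}\,\mathrm B\Big(\frac12,\frac{3\gamma+1}{2\gamma}\Big)A^{-1/\gamma}\delta^{1+1/\gamma}\,T^{2+1/\gamma},
\end{align*}
where $\mathrm B$ is the beta function.

2) If $\log w(\lambda)\sim-\alpha\log\lambda$, where $\alpha>1$, then
$$\log\log\frac1{\PP(T)}\sim\frac{\delta T}\alpha.$$
\end{thm}

We work on the interval $[-L,L]$, $L=T/2$, and put $\varphi(t)=\delta\sqrt{L^2-t^2}$. Note that
\begin{equation}\label{mod}
|\varphi(t)-\varphi(t')|\le\delta\sqrt{2\eta}\,L\qquad\text{if }|t-t'|\le\eta L.
\end{equation}
Throughout, $0<\eta<1/2$ is fixed and $L$ is large depending on $\eta$.

\begin{proof}
The first two claims take the place of propositions \ref{orthant} and \ref{profile}. They use the Bessel functions $I_0$ and $K_0$.

\begin{claim}\label{c5}
For every $R\ge1$,
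$$\PP(T)\le e^{-R^2/2}+\Prob(X\in\mathcal K),\qquad\mathcal K=\Big\{x:\ \int_{-L}^L|x|e^\varphi\,dt\le CL^2R\Big\}.$$
\end{claim}

\begin{proofclaim}
We use the Kaiser window $I_0(\varphi)$. It is at least $e^\varphi/(CL)$ and satisfies the classical identity
$$\int_{-L}^LI_0(\varphi(t))e^{i\lambda t}\,dt=2L\sinc\big(L\sqrt{\lambda^2-\delta^2}\big).$$
Hence the Gaussian variable $\int_{-L}^L X I_0(\varphi)\,dt$ has standard deviation at most $CL$. It exceeds $CLR$ with probability at most $e^{-R^2/2}$. If it does not, and $X$ is positive, then $X\in\mathcal K$.
\end{proofclaim}

\begin{claim}\label{c6}
For every $R>0$,
$$\PP(T)\ge\exp\big(-\tfrac12R^2e^{2\eta L}\big)\,\Prob\big(|X|<Re^{-\varphi}\text{ on }[-L,L]\big).$$
\end{claim}

\begin{proofclaim}
By \eqref{CM} it suffices to find a real function $h$ of Cameron--Martin norm at most $e^{\eta L}$ such that $h\ge e^{-\varphi}$ on $[-L,L]$. Recall that the square of this norm for $h=\int e^{i\lambda t}q(\lambda)\,d\lambda$ is $\int|q|^2/w$. Since $\eta$ is arbitrary, the bound $e^{6\delta\sqrt\eta L}$ will do.

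Put $L'=(1+2\eta)L$ and $\delta'=\delta+1/L$. For $|t|\le(1+\eta)L$,
$$H(t):=\int_\R e^{i\delta'(L'\sinh u+t\cosh u)}\,du=2K_0\big(\delta'\sqrt{L'^2-t^2}\big),$$
and the improper integral converges uniformly. This follows from the formula $\int_\R e^{ia\sinh u}du=2K_0(a)$ by a shift of $u$.

Let $M=6\delta+1$ and $n=\lceil ML\rceil$. Let $\beta$ be the $n$-fold convolution of the uniform probability density on $[-\eta L/n,\eta L/n]$. Since $K_0(x)\ge e^{-x}/(C+Cx)$, for $|t|\le L$ we have
$$\int_\R e^{i\delta'(L'\sinh u+t\cosh u)}\hat\beta(\delta'\cosh u)\,du=(H*\beta)(t)\ge e^{-\varphi(t)-5\delta\sqrt\eta L}.$$
With $b=2eM/\eta$ we have $|\hat\beta(\lambda)|\le e^{-n}(b/|\lambda|)^n$. Therefore restricting the integral to $\delta'\cosh u\le b$ changes it only by $O(e^{-ML})$.

The real part of the restricted integral is the Fourier transform of a measure on $\delta'\le|\lambda|\le b$, whose total variation is bounded independently of $L$. Multiply this real part by $\sinc^2(t/2L)$. The product is at least $\frac14e^{-\varphi-5\delta\sqrt\eta L}$ on $[-L,L]$. Its Fourier transform is $O(L)$ and is supported in $\delta\le|\lambda|\le b+1$, where $w$ is bounded below. So its Cameron--Martin norm is $O(L)$, and it remains to multiply by $4e^{5\delta\sqrt\eta L}$.
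\end{proofclaim}

I) \emph{Stretched exponential tails.} Let $B$ be defined by $AB^\gamma=2\delta+4$. Put $\Delta=\eta L^{1/\gamma}$ and $k_0=\lceil B/\eta\rceil$. The double integral in the statement, with its factor $1/4\pi$, equals $JL^{2+1/\gamma}$, where
$$J=\frac1{2\pi}\int_0^\infty\!\!\int_{-1}^1\big(2\delta\sqrt{1-\tau^2}-Ax^\gamma\big)_+d\tau\,dx.$$

We start with the upper bound for $\PP(T)$. Apply claim \ref{c5} with $R^2=L^{3+1/\gamma}$. For $1\le k\le k_0$ put
$$F_k=[k\Delta,(k+1-\eta)\Delta],\qquad v_k=\inf_{F_k}w\ge e^{-A((k+1)\Delta)^\gamma-o(L)}.$$
Let $X'$ be the process with spectral density $v_k$ on $\pm F_k$ and zero elsewhere. By Anderson's inequality, $\Prob(X\in\mathcal K)\le\Prob(X'\in\mathcal K)$.

Let $X_k$ be the complex process formed by the frequencies of $X'$ that lie in $F_k$. The values $X_k(t)$ at the points $t\in2\pi|F_k|^{-1}\Z$, for all $k$, are independent rotation invariant complex Gaussians with variances $v_k|F_k|$.

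These values can be recovered from $X'$ locally. Let $n=2\lceil L/2\rceil$, and let $\chi$ be the probability density proportional to $\sinc^n(\eta L\lambda/n)$. Since $\Delta\to\infty$, its mass outside $[-\eta\Delta/2,\eta\Delta/2]$ is at most $e^{-(\delta+2)L}$. Convolve $\chi$ with the indicator of the $\eta\Delta/2$-neighborhood of $F_k$. The result is the Fourier transform of a function $g_k$ supported in $[-\eta L,\eta L]$, with $|g_k|\le\Delta$. The difference $X_k(t)-(X'*g_k)(t)$ has standard deviation $O(e^{-(\delta+2)L})$. So, outside an event of probability $\exp(-e^L)$, it is at most $e^{-(\delta+1)L}$ at all our points in $[-L,L]$.

If in addition $X'\in\mathcal K$, then \eqref{mod} gives
$$|X_k(t)|\le e^{-\varphi(t)+2\delta\sqrt\eta L}$$
at all our points with $|t|\le(1-\eta)L$. By independence, the probability of these inequalities is at most
$$\exp\Big(-\sum_{k,t}\big(2\varphi(t)-A((k+1)\Delta)^\gamma-4\delta\sqrt\eta L-o(L)\big)_+\Big).$$
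Divided by $L^{2+1/\gamma}$, the sum is a Riemann sum. It tends to $J$ as $L\to\infty$ and then $\eta\to0$.

For the lower bound apply claim \ref{c6} with $R=e^{-\eta L}$. Split $X$ into independent processes $Y_k$ with spectra in $\pm[k\Delta,(k+1)\Delta]$, $0\le k<k_0$, and an independent remainder. The variances of the remainder and of its derivative are at most $e^{-(2\delta+4)L+o(L)}$. Hence, with probability at least $1/2$, its modulus is at most $e^{-\varphi-2\eta L}$ on $[-L,L]$.

It suffices to impose the same bound on each $Y_k$. The variance of $Y_k$ is at most $e^{-A(k\Delta)^\gamma+o(L)}$. By lemma \ref{band} with $f=\varphi+2\eta L$, and by \eqref{mod},
$$-\log\PP(T)\le o(L^{2+1/\gamma})+\sum_{k<k_0}\sum_t\big(2\varphi(t)-A(k\Delta)^\gamma+C\sqrt\eta L\big)_+.$$
Here $t$ runs over the points of $2\pi((1+\eta)\Delta)^{-1}\Z$ with $|t|\le(1+\eta)L$, the function $\varphi$ is extended by zero, and $C$ depends only on $\delta$. After division by $L^{2+1/\gamma}$ this is again a Riemann sum tending to $J$. Part 1 is proved.

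\medskip

II) \emph{Power tails.} Put $R=e^{\delta L/\alpha}$ and $a=Re^{-\delta L}=R^{1-\alpha}$. We must show that $\log\log(1/\PP(T))\sim\log R^2$.

For the upper bound on $\PP(T)$, take $\eta<\delta/\alpha$ and $\Delta=R^2e^{-\eta L}$. Let $Y$ have the constant spectral density $\inf_{[\Delta,2\Delta]}w$ on $\pm[\Delta,2\Delta]$. Its standard deviation is $\sigma=\Delta^{(1-\alpha)/2+o(1)}$, which is exponentially larger than $a$. By Anderson's inequality,
$$\Prob(X\in\mathcal K)\le\Prob\Big(\int_{-1}^1|Y|\le ae^{o(L)}\Big).$$
The values of $Y$ on any translate of $2\pi\Delta^{-1}\Z$ are independent. Averaging over the translates and using Jensen's inequality, we get
$$\E\exp\Big(-\frac\Delta{2\pi\sigma}\int_{-1}^1|Y|\Big)\le e^{-c_1\Delta}$$
with an absolute constant $c_1>0$. Since $ae^{o(L)}/\sigma\to0$, Markov's inequality gives $\Prob(X\in\mathcal K)\le e^{-c_1\Delta/2}$. By claim \ref{c5},
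$$\log\log(1/\PP(T))\ge\log R^2-\eta L-O(1).$$

For the lower bound take $\Delta=R^2e^{\eta L}$. The part of $X$ with frequencies $2^k\Delta\le|\lambda|<2^{k+1}\Delta$ has standard deviation $(2^k\Delta)^{(1-\alpha)/2+o(1)}$. By Dudley's entropy bound, the expected maximum of its modulus on $[-L,L]$ is larger by a factor of at most $C\sqrt{\log(2^k\Delta L)}$. The sum of these expectations over $k\ge0$ is $o(a)$. So the part of $X$ with $|\lambda|\ge\Delta$ has modulus at most $a/3$ on $[-L,L]$ with probability at least $1/2$.

By lemma \ref{band}, the remaining part satisfies the same bound with probability at least $e^{-CL^2\Delta}$. Now claim \ref{c6} gives
$$\log\log(1/\PP(T))\le\log R^2+3\eta L.$$
Since $\eta$ is arbitrary, part 2 follows.
\end{proof}

\section{Technical lemmas}\label{tech}

The following standard facts about a centered Gaussian element $\xi$ were used above; see \cite{LS,L}. Let $K$ be a symmetric convex set. Anderson's inequality says that $\Prob(\xi\in K)$ does not increase when a constant, or an independent random element, is added to $\xi$. For $h$ in the Cameron--Martin space,
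\begin{equation}\label{CM}
\Prob(\xi\in K+h)\ge e^{-\|h\|^2/2}\,\Prob(\xi\in K).
\end{equation}
The Khatri--\v Sid\'ak inequality says that $\Prob(|\xi_j|\le a_j\ \forall j)\ge\prod_j\Prob(|\xi_j|\le a_j)$. Finally, Gaussian concentration gives, for the supremum norm and an absolute constant $c_2>0$,
\begin{equation}\label{conc}
\Prob\big(\|\xi\|_\infty>u\,\E\|\xi\|_\infty\big)\le2e^{-c_2u^2},\qquad u>0.
\end{equation}

\begin{lem}\label{box}
In the notation of section \ref{det},
$$3^{-n}\Phi_\Gamma(a)\le\Prob(|\xi_j|\le a_j\ \forall j)\le e^{n/2}\Phi_\Gamma(a),$$
$$|\log\Phi_\Gamma(a)-\log\Phi_\Gamma(a')|\le\sum_j|\log a_j-\log a_j'|.$$
\end{lem}

\begin{proof}
We have $\Phi_\Gamma(a)=\E\exp(-\frac12\sum\xi_j^2/a_j^2)$, which gives the upper bound at once. For the lower bound, tile $\R^n$ by translates of the box. By Anderson's inequality none of them is more probable than the box itself, and
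$$\sum_{k\in\Z}e^{-(2|k|-1)_+^2/2}<3.$$
The derivative of $\log\Phi_\Gamma$ with respect to $\log a_j$ equals $1-a_j^2((D^2+\Gamma)^{-1})_{jj}$. It lies in $[0,1]$, which proves the last inequality.
\end{proof}

\begin{lem}\label{transfer}
Let $\rho$ be a regular measure with support $\Sigma\subset[-b,b]$, and let $0<\e<\pi/b$. Then the image of $\rho$ under $\lambda\mapsto e^{i\e\lambda}$ is regular.
\end{lem}

\begin{proof}
The map is conformal near $[-b,b]$. So it preserves positivity of capacity and, by Wiener's criterion, continuity of the Green function.

Let $\deg p\le N$ and $\|p\|_{\Sigma(\e)}=1$. By the Bernstein--Walsh inequality, $F(\lambda)=p(e^{i\e\lambda})$ is at most $e^{CN}$ in modulus on the disk $|\lambda|\le2b$. Hence a Taylor polynomial of $F$ of degree $O(N)$ approximates it on $\Sigma$ within $e^{-N}$. Applying \eqref{BM} to this polynomial, we get
$$1-e^{-N}\le e^{o(N)}\big(\|F\|_{L^2(\rho)}+e^{-N}\big).$$
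Thus $\|F\|_{L^2(\rho)}\ge e^{-o(N)}$, as required.
\end{proof}

\begin{lem}\label{band}
Fix $0<\eta<1$ and $M\ge1$, and let $L,\Delta$ be sufficiently large. Let $Y$ be a stationary Gaussian process of variance $\sigma^2\le M$, whose spectral density is supported in $\pm[\lambda_0,\lambda_0+\Delta]$, $\lambda_0\ge0$. For a continuous function $f:[-L,L]\to[0,ML]$ put $f^*(s)=\max\{f(t):|t-s|\le\eta L\}$. Then
$$-\log\Prob\big(|Y|\le e^{-f}\text{ on }[-L,L]\big)\le CL\Delta\log(L\Delta)+2\sum_s\big(f^*(s)+\log\sigma\big)_+,$$
where $s$ runs over the points of $\Lambda=2\pi((1+\eta)\Delta)^{-1}\Z$ with $|s|\le(1+\eta)L$.
\end{lem}

\begin{proof}
Write $Y(t)=\operatorname{Re}\big(e^{i(\lambda_0+\Delta/2)t}Z(t)\big)$. Here $Z$ is a complex stationary process with spectrum in $[-\Delta/2,\Delta/2]$, whose real and imaginary parts have variance $\sigma^2$. With $n=\lceil L\rceil$, the sampling theorem gives
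$$Z(t)=\sum_{s\in\Lambda}Z(s)\theta(t-s),\qquad\theta(u)=\sinc\Big(\frac{(1+\eta)\Delta u}2\Big)\sinc^n\Big(\frac{\eta\Delta u}{2n}\Big).$$
We have $|\theta|\le1$, and
$$|\theta(u)|\le\Big(\frac4{\eta^2\Delta}\Big)^n\Big(\frac{\eta L}{|u|}\Big)^n\qquad\text{for }|u|\ge\eta L.$$

Require $|\operatorname{Re}Z(s)|$ and $|\operatorname{Im}Z(s)|$ to be at most $e^{-f^*(s)}/(10L\Delta)$ when $|s|\le(1+\eta)L$, and at most $|s|\Delta$ at the other points of $\Lambda$. Let $|t|\le L$. The terms of the series with $|s-t|\le\eta L$ then contribute at most $e^{-f(t)}/2$. The others contribute at most
$$C_\eta L^2\Delta^2\Big(\frac4{\eta^2\Delta}\Big)^n\le\frac12e^{-ML}.$$
Hence $|Y(t)|\le e^{-f(t)}$.

It remains to apply the Khatri--\v Sid\'ak inequality. The conditions with $|s|>(1+\eta)L$ together contribute a factor of at least $1/2$. For the others we use the fact that a centered Gaussian variable of variance $\sigma^2$ lies in $[-a,a]$ with probability at least $\frac12\min(1,a/\sigma)$.
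\end{proof}

\section{The Bergweiler--Eremenko theorem in the extremal form}\label{app}

We need the following part of \cite[Theorem 1]{BE}. Let $\mu$ be a probability measure on $\C$ that is symmetric with respect to the real axis. Suppose that its potential
$$u_\mu(z)=\int\big(\log|z-\zeta|-\log^+|\zeta|\big)\,d\mu(\zeta)$$
satisfies $u_\mu(z)\le u_\mu(|z|)$ on $\C$. Then $\mu$ is a weak limit of normalized zero counting measures of polynomials with positive coefficients.

\begin{lem}\label{approx}
In the notation of section \ref{poly}, for every $r>0$
$$U(r)=\sup\{n^{-1}\log p(r):\ n\ge1,\ p\in\mathcal P_n\}.$$
\end{lem}

\begin{proof}
The supremum is at most $U(r)$, because $n^{-1}\log|p|$ is admissible.

By proposition \ref{V}, the theorem just quoted applies to $\mu_V$. Let $p_k$ be the corresponding polynomials and $n_k$ their degrees. The map $\zeta\mapsto\log|\cdot-\zeta|-\log^+|\zeta|$ is continuous from $\hat\C$ to $L^1_{loc}(\C)$. Hence the potentials of the counting measures converge in $L^1_{loc}$. After multiplying each $p_k$ by a positive constant we may assume that
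$$v_k=n_k^{-1}\log|p_k|\to V\quad\text{in }L^1_{loc}.$$
By Hartogs' lemma, $\limsup_k\max_\Sigma v_k\le0$. Since the coefficients are positive, $v_k(r)=\max_{|z|\le r}v_k$, and therefore
$$\liminf_kv_k(r)\ge\sup_{|z|<r}V(z)=U(r).$$
The polynomials $p_k/\|p_k\|_\Sigma\in\mathcal P_{n_k}$ now give the opposite inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} W. Bergweiler and A. Eremenko, \emph{Distribution of zeros of polynomials with positive coefficients}, Ann. Acad. Sci. Fenn. Math. 40 (2015), 375--383.

\bibitem{BB} R. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010), 337--394.

\bibitem{BHS} S. Borodachov, D. Hardin and E. Saff, \emph{Discrete Energy on Rectifiable Sets}, Springer, 2019.

\bibitem{BMS} A. Bray, S. Majumdar and G. Schehr, \emph{Persistence and first-passage properties in nonequilibrium systems}, Adv. Phys. 62 (2013), 225--361.

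\bibitem{FFJNN} N. Feldheim, O. Feldheim, B. Jaye, F. Nazarov and S. Nitzan, \emph{On the probability that a stationary Gaussian process with spectral gap remains non-negative on a long interval}, Int. Math. Res. Not. (2020), 9210--9227.

\bibitem{FFM} N. Feldheim, O. Feldheim and S. Mukherjee, \emph{Persistence and ball exponents for Gaussian stationary processes}, Comm. Pure Appl. Math. (2025).

\bibitem{FFN} N. Feldheim, O. Feldheim and S. Nitzan, \emph{Persistence of Gaussian stationary processes: a spectral perspective}, Ann. Probab. 49 (2021), 1067--1096.

\bibitem{KK} M. Krishna and M. Krishnapur, \emph{Persistence probabilities in centered, stationary, Gaussian processes in discrete time}, Indian J. Pure Appl. Math. 47 (2016), 183--194.

\bibitem{LS} W. Li and Q.-M. Shao, \emph{Gaussian processes: inequalities, small ball probabilities and applications}, Handbook of Statistics 19, North-Holland, 2001, 533--597.

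\bibitem{L} M. Lifshits, \emph{Gaussian Random Functions}, Kluwer, 1995.

\bibitem{P} A. Poltoratski, \emph{Spectral gaps for sets and measures}, Acta Math. 208 (2012), 151--209.

\bibitem{Sl} D. Slepian, \emph{The one-sided barrier problem for Gaussian noise}, Bell System Tech. J. 41 (1962), 463--501.

\bibitem{ST} H. Stahl and V. Totik, \emph{General Orthogonal Polynomials}, Cambridge University Press, 1992.

\bibitem{Z} V. Zaharjuta, \emph{Transfinite diameter, Chebyshev constants, and capacity for compacta in $\C^n$}, Math. USSR Sb. 25 (1975), 350--364.

\end{thebibliography}

\end{document}
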